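# The Recovery Threshold for Non-Abelian Synchronization on the Planar Grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far information travels in group synchronization on the two-dimensional grid. Unknown elements of a compact simple Lie group $G$ sit at the vertices, and their ratios are observed along the links with noise of variance $1/\beta$. As $\beta\to\infty$, the ratio between two vertices at distance $e^{s\beta}$ can be estimated better than by guessing if and only if $s<8\pi/(3c_G)$, where $c_G$ is the adjoint Casimir constant. For rotations of $\mathbb R^3$, the threshold is $4\pi/3$. Below the threshold, the posterior converges to an explicit heat kernel, and a multiscale estimator attains the minimal mean squared error.

As an application, we obtain the limiting two-point function of the planar non-abelian spin model on the Nishimori line, on the exponential length scales of asymptotic freedom.

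## 1 Introduction

In this paper, we study the estimation of group elements $(g_z)_{z\in\mathbb Z^2}$ from noisy observations of $g_z^{-1}g_{z'}$ for neighbors $z,z'$. The target is the ratio $g_x^{-1}g_y$ between two vertices at a large distance $n$. In three or more dimensions, weak noise permits recovery at all distances [1]. For continuous groups in the plane, the range of recovery depends on the noise level, and the problem is to find this range.

It is instructive to begin with real-valued unknowns and Gaussian noise of variance $1/\beta$. Least squares is then optimal, and its error has variance about $\log n/(\pi\beta)$. The natural parameter is therefore $s=\beta^{-1}\log n$. The error grows linearly in $s$, and there is no threshold. Behind this lies a scale invariance: averaging over blocks produces a problem on a coarser grid with the same noise level.

For a non-abelian group, this invariance fails. Observations must be transported to a common frame before they are averaged, and the transport is itself noisy. Each scale thus adds commutator terms to the noise of the next. We show that the best achievable noise level $v$ at length $\ell$ follows, to leading order,
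$$\frac{dv}{d\log \ell}=\kappa v^2,\qquad \kappa:=\frac{3c_G}{8\pi}. \tag{1.1}$$
Started at $1/\beta$, the solution blows up at $s=1/\kappa$. The difficulty is that the number of scales is of order $\beta$, while each changes $v$ by a relative amount of order $1/\beta$. Upper and lower bounds must both be exact to second order. Our contributions are as follows.

- **(I)** We construct a multiscale estimator whose noise level grows at most at the rate (1.1).
- **(II)** We prove that Fisher information is lost at least at this rate, whatever the estimator.
- **(III)** We deduce the sharp threshold, the limit of the posterior, and the limit of the two-point function on the Nishimori line.

Section 1.1 reviews earlier work. Section 2 describes the estimator and states the results. All proofs are in the Supplement.

### 1.1 Related literature

Synchronization was studied for angles by Singer [16], and on grids by Abbe, Massoulié, Montanari, Sly and Srivastava [1]. The latter prove recovery at weak noise in dimension at least three. In the plane, they prove recovery for $\mathbb Z_2$ and its impossibility for $SO(2)$ at fixed noise. Boumal, Singer, Absil and Blondel [4] give Cramér–Rao bounds in terms of the graph Laplacian. On the planar grid these are linear in $s$ and show no threshold. Garban and Spencer [10] use the estimator of [1] to prove continuous symmetry breaking on the Nishimori line [13] in dimension at least three. We know of no earlier result that locates the planar threshold for a non-abelian Lie group.

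Equations such as (1.1) were predicted for spin models without disorder by Polyakov [14] and Friedan [8]. For spins in $G$, their coefficient is $c_G/(8\pi)$, one third of ours. For exponential decay in the planar Heisenberg model without disorder, see Ding, Huang and Yang [7]. Taking a coupling of order $1/\log n$ is familiar from other marginal problems, such as those of Caravenna, Sun and Zygouras [5].

Several of our tools are borrowed. A hierarchical estimator for $\mathbb Z_2$ appears in [1]. Covariant block averaging and local gauge fixing are central to Balaban's work [3], and repairing isolated errors at each scale goes back to Gács [9]. Our information bound improves a Dirichlet problem by a corrector at each scale, as in quantitative homogenization [2, 6]. It is combined with the logarithmic profile of McBryan and Spencer [12] and a van Trees inequality [11].

## 2 Statistical methodology: Multiscale synchronization

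### 2.1 Model and method

Let $G$ be a compact connected Lie group with simple Lie algebra $\mathfrak g$. Fix an invariant inner product on $\mathfrak g$ and an orthonormal basis $t_1,\dots,t_D$. We write $X^a$ for the coordinates of $X\in\mathfrak g$, and $|h|$ for the distance from $h\in G$ to the identity.

Throughout, $\rho$ is a nontrivial irreducible unitary representation. Its Casimir constant is defined by $\sum_a d\rho(t_a)^2=-c_\rho I$, and $c_G$ is that of the adjoint representation. We put
$$\langle M,M'\rangle=\operatorname{Re}\operatorname{tr}(M^*M')/\dim\rho,\qquad \chi_\rho(h)=\langle I,\rho(h)\rangle .$$

A link $e=(z,\mu)$ joins $e^-=z\in\mathbb Z^2$ to its neighbor $e^+$ in the positive direction $\mu\in\{1,2\}$. Distances are measured in the maximum norm, with links and plaquettes located at their lower left vertex. For a function $f$ on vertices, let $\nabla f_e=f_{e^+}-f_{e^-}$ and $\bar f_e=(f_{e^+}+f_{e^-})/2$. In a product along a path, a link traversed backwards contributes its inverse. The product around a cycle is its holonomy.

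For the links of a finite set $\Lambda\subset\mathbb Z^2$, we observe
$$Y_e=g_{e^-}^{-1}Z_e\,g_{e^+}. \tag{2.1}$$
The $g_z$ are Haar distributed, the $Z_e$ have density $p\propto e^{-\beta V}$, and all are independent. For $x,y\in\Lambda$ at distance $n$, define
$$M_\rho=\mathbb E[\rho(g_x^{-1}g_y)\mid Y],\qquad q_\rho=\mathbb E\|M_\rho\|^2 .$$
The minimal mean squared error for estimating $\rho(g_x^{-1}g_y)$ is $1-q_\rho$.

The method has one tuning parameter, a large integer $L$. Among exponentially many links, some will carry large noise, so we begin by repairing these. Put $\theta=\beta^{-1/4}$. For each size of square, fix a spanning tree that contains all boundary links but one.

**Algorithm 1 (CLEAN).**

1. Mark each plaquette whose holonomy $h$ satisfies $|h|>4\theta$.
2. Select each marked plaquette that is lexicographically first among the marked plaquettes within distance $100$.
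3. For a selected plaquette at $z$, consider the square $z+[-10,10]^2$. On each of its non-boundary links, replace the observation by the product of the observations along the tree path between the endpoints.

Next, partition the grid into blocks of $L\times L$ vertices. These are the vertices of a coarser grid. A field $(A_e)$ on the links inside a block $B$ is *divergence-free* if $\sum_{e\subset B}A_e\nabla f_e=0$ for all $f:B\to\mathbb R$. Let $r_L$ be the small radius from Lemma D.2, which makes the solution in step 2 below unique.

**Algorithm 2 (COARSEN).**

1. Apply CLEAN.
2. In each block $B$, find $u:B\to G$, equal to $1$ at the lower left corner, such that $u_{e^-}Y_eu_{e^+}^{-1}=e^{A_e}$ with $A$ divergence-free and $|A_e|\le r_L$. If there is no solution, choose $u$ so that these products equal $1$ on the spanning tree.
3. For a coarse link $E=(B,B')$, let $h_1,\dots,h_L$ be the values of $u_{e^-}Y_eu_{e^+}^{-1}$ on the links from $B$ to $B'$. If all $|h_ih_1^{-1}|\le r_L$, output
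$$Y'_E=\operatorname{av}(h_1,\dots,h_L):=\exp\Big(\frac1L\sum_i\log(h_ih_1^{-1})\Big)h_1 .$$
Otherwise, set $\operatorname{av}(h_1,\dots,h_L):=h_1$ and output this value.

The map $\operatorname{av}$ commutes with left and right multiplication.

**Algorithm 3 (MULTI-SYNC).**

1. Let $K$ be the largest integer with $L^K\le n/\log\beta$. Draw the origin of the block hierarchy uniformly from $\{0,\dots,L^K-1\}^2$.
2. Apply COARSEN $K$ times, obtaining $u^{(0)},\dots,u^{(K-1)}$ and $Y^{(K)}$.
3. Let $x_j$ be the vertex of level $j$ containing $x$. Put $\hat g_x=u^{(K-1)}_{x_{K-1}}\cdots u^{(0)}_{x_0}$, and likewise for $y$.
4. Return $T_L=\hat g_x^{-1}Y^{(K)}_{\mathrm{path}}\hat g_y$. The middle factor is the product along a shortest path from $x_K$ to $y_K$ that stays within distance $2$ of the segment between them.

### 2.2 Theoretical analysis

We let $\beta\to\infty$ with $G$ and $V$ fixed. The objects $\Lambda,x,y$ may depend on $\beta$.

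**Assumption 2.1.**

- **(A-1)** $V$ is smooth and invariant under conjugation and inversion.
- **(A-2)** $V(h)>0$ for $h\ne1$, and $V(e^X)=\frac12|X|^2+O(|X|^4)$.
- **(A-3)** $\beta^{-1}\log n\to s\in(0,\infty]$. For some fixed $\delta>0$, the set $\Lambda$ contains all vertices within distance $\delta n$ of the segment from $x$ to $y$.

The estimator only uses data within distance $O(L^K)=o(n)$ of this segment, so it is well defined. Set
$$s_c:=\frac1\kappa=\frac{8\pi}{3c_G}.$$

**Theorem 2.2 (Performance of MULTI-SYNC).** Under Assumption 2.1 with $s<s_c$,
$$\liminf_{L\to\infty}\ \liminf_{\beta\to\infty}\ \mathbb E\,\chi_\rho(g_xT_Lg_y^{-1})\ \ge\ (1-s/s_c)^{4c_\rho/(3c_G)} .$$

The next result concerns the posterior and thus restricts every estimator.

**Theorem 2.3 (Information bound).** Under Assumption 2.1,
$$\limsup_{\beta\to\infty}q_\rho\le(1-s/s_c)_+^{8c_\rho/(3c_G)} .$$

### 2.3 Optimality and the Nishimori line

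The two bounds match. Let $\mathsf H_\tau$ be the heat kernel measure on $G$, characterized by $\int\rho\,d\mathsf H_\tau=e^{-c_\rho\tau/2}I$.

**Theorem 2.4 (Sharp threshold).** Under Assumption 2.1,
$$\lim_{\beta\to\infty}q_\rho=\Big(1-\frac{3c_G}{8\pi}\,s\Big)_+^{8c_\rho/(3c_G)} . \tag{2.2}$$
If $s\ge s_c$, the posterior law of $g_x^{-1}g_y$ converges weakly, in probability, to Haar measure. If $s<s_c$ and $L\to\infty$ slowly enough, the posterior law of $T_L^{-1}g_x^{-1}g_y$ converges in the same sense to $\mathsf H_\tau$, where
$$\tau=\frac{8}{3c_G}\log\frac1{1-s/s_c}.$$

For small $s$, we have $\tau\approx s/\pi$, as in the real-valued problem. For $SO(3)$ with $V(h)=(3-\operatorname{tr}h)/2$, the quantity $|h|$ is the rotation angle and $c_G=2$. The minimal mean squared error for the rotation matrix then tends to $1-(1-3s/(4\pi))_+^{8/3}$.

**Corollary 2.5.** Assume (A-1) and (A-2), and let $\Lambda$ be the $N\times N$ grid with $\beta^{-1}\log N\to s>0$. Then the average of $q_\rho$ over all pairs $x,y$ converges to the right side of (2.2).

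The spin model on the Nishimori line has quenched disorder $Z$. Its Gibbs measure $\langle\cdot\rangle_Z$ on $G^\Lambda$ has density proportional to $\prod_e p(U_{e^-}Z_eU_{e^+}^{-1})$.

**Corollary 2.6.** Under Assumption 2.1, $\mathbb E\langle\chi_\rho(U_x^{-1}U_y)\rangle_Z$ converges to the right side of (2.2). For the $SU(m)$ model of [10], where $V(h)=m-\operatorname{Re}\operatorname{tr}h$, this reads
$$\frac1m\,\mathbb E\big\langle\operatorname{Re}\operatorname{tr}U_x^*U_y\big\rangle_Z\longrightarrow\Big(1-\frac{3m}{4\pi}s\Big)_+^{\frac43(1-m^{-2})}.$$

Order is therefore lost at distance $\exp((s_c+o(1))\beta)$. We make no claim about the rate of decay beyond that distance.

# Supplement

Section A analyzes the estimator, and Section B proves the information bound. Section C combines the two. Section D collects background facts.

We always take first $L\ge10^4$ large and then $\beta$ large. A constant $C_0\ge1$, depending on $s$ and $G$, is fixed in each main proof. Constants $C$ may depend on $G,V,\rho,C_0$, but not on $L$ or $\beta$. Constants $C_L$ and $O_L$ may also depend on $L$. For random variables, $\|\cdot\|_r$ is the $L^r$ norm.

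## A Proof of Theorem 2.2

We extend the data to all of $\mathbb Z^2$ and condition on the origin of the hierarchy. The first lemma shows that COARSEN preserves the form of the model.

**Lemma A.1.** If the input of COARSEN has the form (2.1), then there are $g',Z',\xi$ with
$$Y'_E=(g'_B)^{-1}Z'_E\,g'_{B'},\qquad g_z=\xi_z\,g'_B\,u_z\quad(z\in B).$$
Here $Z'_E$ and $\xi_z$ are functions of the noise $Z$ within distance $500$ of $B\cup B'$ and of $B$, respectively. These functions commute with translations by $L\mathbb Z^2$ and with global conjugation.

Iterating gives noise fields $Z^{(j)}$. Call a link *large* if $|Z_e|>\theta$. Put $X_e=0$ on large links and $X_e=\log Z_e$ otherwise. We call $Z$ *$v$-regular* if it has the following four properties.

- **(R1)** Its law is invariant under translations and global conjugation. Its restrictions to sets of links at distance at least $3$ are independent.

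By Lemma D.1, this gives $\mathbb EX_e=0$ and $\mathbb EX_e^aX_{e'}^b=\gamma_{ee'}\delta_{ab}$. Define the symmetric $2\times2$ matrix $\Sigma_{\mu\nu}=\sum_z\gamma_{(0,\mu),(z,\nu)}$.

- **(R2)** $\Sigma\le vI$, and $\gamma\le(1+L^{-1/4})vI$ as an operator on $\ell^2$.
- **(R3)** The joint third moments of the $X^a_e$ are at most $v^2(\log L)^{3/4}$ in modulus. Their joint fourth cumulants are at most $v^{9/4}$ in modulus.
- **(R4)** $\|\min(|Z_e|,\theta)\|_{16}\le (Lv)^{1/2}$.

For $v\le C_0/\beta$, Markov's inequality and (R4) give
$$\mathbb P(e\text{ is large})\le C_L\beta^{-4}. \tag{A.1}$$

**Lemma A.2.** Let $1/\beta\le v\le C_0/\beta$. If $Z$ is $v$-regular, then $Z'$ is $v'$-regular, where
$$v'=v+\kappa_Lv^2\log L,\qquad \kappa_L:=\kappa+C(\log L)^{-1/4}.$$

Let $\mathcal G(z,z')$ be the Green function of the graph Laplacian of a block, acting on mean-zero functions. We write $\mathcal G(z)=\mathcal G(z,z)$ for the block containing $z$. Put
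$$\Pi_x=\xi^{(0)}_{x_0}\cdots\xi^{(K-1)}_{x_{K-1}} .$$

**Lemma A.3.** Suppose that $K\log L\le C_0\beta$ and that $Z^{(j)}$ is $v_j$-regular, with $v_j\le C_0/\beta$, for all $j\le K$. Then $\mathbb E\rho(\Pi_x)=m_xI$, where
$$\Big|m_x-\exp\Big(-\frac{c_\rho}2\sum_{j<K}b_j\Big)\Big|\le\frac C{\sqrt{\log L}}$$
for some numbers $0\le b_j\le(1+L^{-1/4})v_j\,\mathcal G(x_j)$.

*Proof of Theorem 2.2.* Fix $C_0>s+2/(1-\kappa s)$. By Lemma D.3, $Z^{(0)}$ is $v_0$-regular for $v_0=\beta^{-1}+\beta^{-3/2}$. The recursion in Lemma A.2 implies $1/v_{j+1}\ge1/v_j-\kappa_L\log L$. Since $K\log L\le(s+o(1))\beta$, induction shows that $v_j\le C_0/\beta$ for all $j\le K$, and that
$$\sum_{j<K}v_j\log L\le\frac1{\kappa_L}\log\frac1{1-\kappa_Ls}+o(1). \tag{A.2}$$

Lemma A.1 gives $g_x=\Pi_xg^{(K)}_{x_K}\hat g_x$, and therefore
$$g_xT_Lg_y^{-1}=\Pi_x\,Z^{(K)}_{\mathrm{path}}\,\Pi_y^{-1}.$$
The path has at most $C_L\log\beta$ links, so the middle factor tends to $1$ in probability by (R4) and (A.1). The outer factors depend on the original noise within distance $2L^K$ of $x$ and of $y$, respectively. They are thus independent, and
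$$\mathbb E\chi_\rho(g_xT_Lg_y^{-1})=\operatorname{Re}(m_x\overline{m_y})+o(1).$$

Now average over the origin. Each $x_j$ and $y_j$ is uniform in its block, so $\mathcal G(x_j)$ and $\mathcal G(y_j)$ have mean $\log L/(2\pi)+O(1)$ by (A.7) below. Apply Lemma A.3, Jensen's inequality and (A.2), and let $L\to\infty$. The resulting lower bound is $(1-\kappa s)^{c_\rho/(2\pi\kappa)}$, as claimed. ∎

### A.1 Proof of Lemma A.1

We first describe the effect of CLEAN.

**Lemma A.4.** The cleaned data have the form (2.1), with $g_z$ replaced by $\tilde g_z=\epsilon_zg_z$ and $Z$ by some $\tilde Z$. Both $\epsilon$ and $\tilde Z$ are functions of the noise within distance $500$, commuting with translations and conjugation. Moreover:

- (a) If no link within distance $30$ of $e$ is large, then $\tilde Z_e=Z_e$ and $\epsilon_{e^-}=1$.
- (b) If the large links within distance $500$ of $e$ have mutual distances at most $2$, then $|\tilde Z_e|\le C_1\theta$ for an absolute constant $C_1$.

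*Proof.* Holonomies of $Y$ and $Z$ are conjugate, and products along paths preserve the form (2.1). Cleaning $Y$ therefore amounts to cleaning $Z$. Call the result $\hat Z$.

Consider each location $z_0$ of a large link that is lexicographically first among such locations within distance $100$. In the interior of $z_0+[-20,20]^2$, define $\epsilon$ by requiring that
$$\tilde Z_e:=\epsilon_{e^-}\hat Z_e\epsilon_{e^+}^{-1}$$
equal $1$ on all tree links with an interior endpoint. Put $\epsilon=1$ elsewhere. Locality and equivariance are clear. Since every marked plaquette contains a large link, (a) follows.

For (b), we may assume that there is a large link within distance $30$ of $e$. Let $z_0$ be the first location in its cluster. All marked plaquettes nearby lie within distance $3$ of $z_0$. If there are any, exactly one is selected, and the boundary of its square has no large link. After cleaning, all plaquettes of that square have trivial holonomy, except for one whose holonomy has the size of the boundary holonomy, at most $80\theta$.

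In either case, all plaquettes in $z_0+[-20,20]^2$ have holonomy of size at most $80\theta$. On the tree of this larger square, $|\tilde Z_e|\le\theta$. Every other link of the square closes a simple cycle with the tree. Its holonomy is a product of conjugates of at most $1600$ plaquette holonomies or their inverses. Links outside the square are unchanged, and (b) follows. ∎

*Proof of Lemma A.1.* Let $o$ be the corner of $B$. The field $\tilde g_ou_z\tilde g_z^{-1}$ is the result of step 2 of COARSEN applied to $\tilde Z$, so it depends on the noise alone.

If $|\tilde Z_e|\le C_1\theta$ throughout $B$, Lemma D.2 gives $u_z\tilde g_z^{-1}=c_Be^{\phi_z}$ for some $c_B\in G$, where $\phi=\phi(\log\tilde Z)$. In this case put $g'_B=c_B^{-1}$. Otherwise put $g'_B=\tilde g_o$. In both cases, $g'_Bu_z\tilde g_z^{-1}$ is an equivariant function of $\tilde Z$ on $B$. The assertions follow from Lemma A.4 and the equivariance of $\operatorname{av}$. ∎

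In particular, suppose that no link within distance $500$ of the blocks is large. Then $\xi_z=e^{-\phi_z}$ and $\log Z'_E=\Phi_E(X)$, where
$$\Phi_E(X):=\log\operatorname{av}\big(e^{A_e}:e\text{ from }B\text{ to }B'\big),\qquad e^{A_e}:=e^{\phi_{e^-}}e^{X_e}e^{-\phi_{e^+}} .$$
This function is smooth near $0$. Let $\Phi_{1,E},\Phi_{2,E},\Phi_{3,E}$ be its homogeneous Taylor terms. We omit $E$ when it is fixed.

### A.2 Auxiliary results for the proof of Lemma A.2

Give weight $w_E(e)=\min(i,2L-i)/L^2$ to the links parallel to $E$ that join the $i$th and $(i+1)$st layers of $B\cup B'$. All other links have weight zero. Then
$$w_E(e)\le\frac1L,\qquad \sum_ew_E(e)=L,\qquad \sum_Ew_E(e)=\frac1L. \tag{A.3}$$

Let $\varphi$ be the linear part of $\phi$. In each block it has mean zero and satisfies $\nabla\varphi=PX$, where $P$ is the orthogonal projection onto gradients. By (D.1),
$$A_e=X_e-\nabla\phi_e+R_e+O_L(|X|^3),\qquad R_e:=[\bar\varphi_e,\,X_e-\tfrac12\nabla\varphi_e]. \tag{A.4}$$

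Formula (D.1) also shows that $\Phi_E$ equals the arithmetic mean of the $A_e$ over the crossing links, up to cubic terms. Inside each block, $w_E$ is a gradient and $A$ is divergence-free. This mean therefore equals $\sum_ew_E(e)A_e$. Summation by parts gives
$$\sum_ew_E(e)\nabla\phi_e=L^{-2}\Big(\sum_{B'}\phi-\sum_B\phi\Big)=0 .$$
Hence
$$\Phi_1=\sum_ew_E(e)X_e,\qquad \Phi_2=\sum_ew_E(e)R_e=\sum_{e,e'}Q_{ee'}[X_e,X_{e'}] \tag{A.5}$$
for a real antisymmetric kernel $Q$.

The Laplacian of the block $\{0,\dots,L-1\}^2$ has orthonormal eigenfunctions and eigenvalues
$$\psi_k(z)\propto\cos\big(k_1(z_1+\tfrac12)\big)\cos\big(k_2(z_2+\tfrac12)\big),\qquad \lambda_k=4\sin^2\tfrac{k_1}2+4\sin^2\tfrac{k_2}2,$$
for $k\in\frac\pi L\{0,\dots,L-1\}^2$. They satisfy $|\psi_k|\le2/L$ and $|\nabla\psi_k|\le2\sqrt{\lambda_k}/L$. Sums over $k$ exclude $k=0$. We have
$$\varphi=\sum_k\lambda_k^{-1/2}W_k\psi_k,\qquad W_k:=\lambda_k^{-1/2}\sum_{e\subset B}X_e\nabla\psi_{k,e}. \tag{A.6}$$
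Since $\lambda_k=|k|^2+O(|k|^4)$ and $\lambda_k\ge|k|^2/C$, comparison with integrals gives
$$\frac1{L^2}\sum_k\lambda_k^{-1}=\frac{\log L}{2\pi}+O(1),\qquad \frac1{L^2}\sum_k\lambda_k^{-1/2}\le C. \tag{A.7}$$
Thus $\mathcal G(z)\le C\log L$, and the coefficient of each $X_e$ in $\varphi_z$ is bounded by $C$.

For a weight $h$ on the links inside $B$, define
$$U_B(h)=\frac1L\sum_{e\subset B}h_eR_e,\qquad U_E^\times=\frac1L\sum_{e\text{ from }B\text{ to }B'}R_e .$$
The next lemma produces the constant $\kappa$.

**Lemma A.5.**

- (a) $\sum_{|e-e'|\le4}|Q_{ee'}|\le CL$.
- (b) Let the $X_e^a$ be independent standard Gaussians. Then $\|U_E^\times\|_2\le C$ and $\|\Phi_2\|_2^2\le C\log L$. If $h_{(z,\mu)}=\omega_\mu$ for a unit vector $\omega\in\mathbb R^2$, then
$$\operatorname{Var}U_B(h)^1\le\kappa\log L+C .$$

*Proof.* We have $\Phi_2=U_B(Lw_E)+U_{B'}(Lw_E)+U_E^\times$. By (A.6),
$$U_B(h)=\frac1L\sum_k\lambda_k^{-1/2}\Big[W_k,\ \sum_{e\subset B}\big((I-\tfrac12P)(h\bar\psi_k)\big)_eX_e\Big]. \tag{A.8}$$
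Also,
$$U_E^\times=\frac1{2L}\sum_e\big([\varphi_{e^-}+\varphi_{e^+},X_e]-[\varphi_{e^-},\varphi_{e^+}]\big). \tag{A.9}$$

(a) Each bracket in (A.8) and (A.9) has a kernel of rank one. For such a kernel,
$$\sum_{|e-e'|\le4}|\alpha_e\alpha'_{e'}|\le C\|\alpha\|_{\ell^2}\|\alpha'\|_{\ell^2}.$$
For $|h|\le1$, (A.8) therefore contributes at most $CL^{-1}\sum_k\lambda_k^{-1/2}\le CL$. The contribution of (A.9) is at most $C\log L$. Antisymmetrization preserves these bounds.

(b) The first part of (A.9) has variance at most $C\log L/L$. The second has variance at most $CL^{-2}\sum\mathcal G(z,z')^2$, where $z,z'$ range over one side of a block. The restriction of $\mathcal G$ to a side is diagonal in the cosine basis. Its $i$th eigenvalue is at most
$$CL\sum_{i'\ge0:\,(i,i')\ne0}(i^2+i'^2)^{-1}\le \frac{CL}{1+i}.$$
Hence $\|U^\times_E\|_2\le C$.

In (A.8), split $I-\frac12P=(I-P)+\frac12P$. The $W_k$ are independent standard Gaussians, independent of $(I-P)X$, so the two parts are uncorrelated. By Lemma D.1, each coordinate of the first part has variance $c_GL^{-2}\sum_k\lambda_k^{-1}\|(I-P)h\bar\psi_k\|^2$.

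The second part has the form $\sum m_{kk'}[W_k,W_{k'}]$. Each of its coordinates has variance
$$c_G\sum(m_{kk'}^2-m_{kk'}m_{k'k})\le2c_G\sum m_{kk'}^2=\frac{c_G}{2L^2}\sum_k\lambda_k^{-1}\|Ph\bar\psi_k\|^2 .$$
Altogether,
$$\operatorname{Var}U_B(h)^1\le\frac{c_G}{L^2}\sum_k\lambda_k^{-1}\Big(\|h\bar\psi_k\|^2-\frac12\|Ph\bar\psi_k\|^2\Big). \tag{A.10}$$
With (A.7), this proves the bound on $\Phi_2$.

For constant $\omega$, the variance is a quadratic form in $\omega$ with the symmetries of the square. We may thus take $\omega=(1,0)$, and then $\|h\bar\psi_k\|\le1$. For $k_1k_2\ne0$, let $\psi'_k$ be $\psi_k$ with its first cosine replaced by a sine. Direct summation gives
$$\sum_{e\subset B}h_e\bar\psi_{k,e}\nabla\psi'_{k,e}=(1-2/L)\sin k_1,\qquad \|\nabla\psi'_k\|^2\le\lambda_k .$$
Consequently, $\|Ph\bar\psi_k\|^2\ge(1-2/L)^2\sin^2k_1/\lambda_k$.

Since $\sin^2k_1+\sin^2k_2=\lambda_k+O(\lambda_k^2)$, symmetry and (A.7) give
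$$L^{-2}\sum_{k_1k_2\ne0}\frac{\sin^2k_1}{\lambda_k^2}=\frac{\log L}{4\pi}+O(1).$$
The right side of (A.10) is therefore at most $c_G(\frac1{2\pi}-\frac1{8\pi})\log L+C=\kappa\log L+C$. ∎

The cubic term need not be computed, because gauge symmetry controls the only average of it that matters.

**Lemma A.6.** Let $Z$ be $v$-regular. Let $\sigma:\mathbb Z^2\to\mathfrak g$ be linear, with $|\nabla\sigma_e|\le v$. Then
$$\big|\mathbb E\,D\Phi_3(X)[\nabla\sigma]\big|\le CLv^2\sqrt{\log L}.$$

*Proof.* We first derive an identity for deterministic $X$ near $0$. Replace $e^{X_e}$ by $e^{-\tau\sigma_{e^-}}e^{X_e}e^{\tau\sigma_{e^+}}$. By uniqueness in Lemma D.2, $e^{\phi_z}$ becomes $c_B(\tau)e^{\phi_z}e^{\tau\sigma_z}$, where the smooth curve $c_B(\tau)$ keeps the mean of $\phi$ at zero. Then $e^{\Phi}$ becomes $c_B(\tau)e^\Phi c_{B'}(\tau)^{-1}$.

Put $\eta_B=-\dot c_B(0)$. With $\mathcal D$ from (D.2), differentiation at $\tau=0$ gives
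$$D\Phi(X)\big[\big(\mathcal D(X_e;\sigma_{e^-},\sigma_{e^+})\big)_e\big]=\mathcal D(\Phi;\eta_B,\eta_{B'}),\qquad \sum_{z\in B}\mathcal D(\phi_z;\eta_B,\sigma_z)=0 . \tag{A.11}$$

The second equation determines $\eta_B$ as a linear function of $\sigma$, and gives $\eta_B=\sigma$ if $\sigma$ is constant. Let $\sigma_B$ be the block mean of $\sigma$. The function $\sigma-\sigma_B$ is the same in every block, up to translation. Hence
$$\eta_B=\sigma_B+\eta^{(1)}_B+\eta^{(2)}_B+O_L(|X|^3),$$
where $\eta_B^{(i)}$ is the same homogeneous polynomial of degree $i$ in the noise of each block. By (D.2),
$$\eta_B^{(1)}=-\frac1{2L^2}\sum_{z\in B}[\sigma_z-\sigma_B,\varphi_z].$$

The terms of degree two in the first equation of (A.11) yield the polynomial identity
$$\begin{aligned}
D\Phi_3[\nabla\sigma]={}&2\sum_{e,e'}Q_{ee'}\big[[\bar\sigma_e,X_e],X_{e'}\big]-\tfrac1{12}\sum_ew_E(e)\big[X_e,[X_e,\nabla\sigma_e]\big]\\
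&+\eta^{(2)}_{B'}-\eta^{(2)}_B-\tfrac12[\sigma_B+\sigma_{B'},\Phi_2]\\
&-\tfrac12[\eta_B^{(1)}+\eta_{B'}^{(1)},\Phi_1]+\tfrac1{12}\big[\Phi_1,[\Phi_1,\sigma_{B'}-\sigma_B]\big].
\end{aligned}$$

Now take expectations. By antisymmetry of $Q$, the first sum has mean
$$-c_G\sum Q_{ee'}\gamma_{ee'}(\bar\sigma_e-\bar\sigma_{e'}).$$
This is $O(Lv^2)$ by Lemma A.5(a). The second sum has mean $O(Lv^2)$ by (A.3). The middle line has mean zero, by stationarity and $\mathbb E\Phi_2=0$.

Finally, (R2) gives $\|\Phi_1\|_2\le C\sqrt v$ and $\|\varphi_z\|_2\le C\sqrt{v\log L}$. The last line thus has mean $O(Lv^2\sqrt{\log L})$. ∎

### A.3 Proof of Lemma A.2

Property (R1) for $Z'$ follows from Lemma A.1. Let $N_E$ be the maximum of $\min(|Z_e|,\theta)$ over the links within distance $500$ of $B\cup B'$. By (R4), $\|N_E\|_{16}\le CL^{5/8}\sqrt v$.

*Verification of (R4).* Suppose that no two of these links at distance at least $3$ are both large. By Lemma A.4, $\log\tilde Z$ and $X$ then differ on at most $C$ links of $B\cup B'$, and by at most $CN_E$. Therefore
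$$|Z'_E|\le|\Phi_1(X)|+CN_E/L+C_L\theta N_E .$$
Split the sum $\Phi_1$ into nine sums of independent terms. Rosenthal's inequality (D.3) gives $\|\Phi_1\|_{16}\le C\sqrt v$.

The excluded event has probability at most $C_L\beta^{-8}$, by (A.1) and (R1). It contributes at most $C_L\theta\beta^{-1/2}=o(\sqrt v)$ to the norm in (R4). In total, $\|\min(|Z'_E|,\theta)\|_{16}\le C\sqrt v$, which proves (R4).

*Taylor expansion.* If $N_E\le\theta/C_L$, then $X'_E=\Phi_E(X)$. The complementary event has probability $O_L(\beta^{-4})$, and on it $X'_E$ and the $\Phi_i$ are $O_L(\theta)$. It follows that
$$|X'_E|\le C_LN_E,\qquad|\Phi_i|\le C_LN_E^i,\qquad\|X'_E-\Phi_1-\Phi_2-\Phi_3\|_2\le C_Lv^2. \tag{A.12}$$

By (R3), fourth moments of $X$ agree up to $v^{9/4}$ with those of a Gaussian field having the same covariance. If a Gaussian vector has covariance at most $cI$, the variance of a quadratic form in it is at most $c^2$ times its variance under the standard Gaussian law. With Lemma A.5(b), this gives
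$$\|\Phi_1\|_4\le C\sqrt v,\qquad\|\Phi_2\|_2\le Cv\sqrt{\log L}. \tag{A.13}$$

*Verification of (R3).* A joint cumulant of $X$ vanishes unless its links lie within bounded distance of each other. By (A.3), the third moments of the $\Phi_{1,E}$ are therefore at most $CL^{-1}v^2(\log L)^{3/4}$. Their fourth cumulants are at most $CL^{-2}v^{9/4}$.

By (A.12), (A.13) and Hölder's inequality, passing from $\Phi_1$ to $X'$ changes third moments by at most $Cv^2\sqrt{\log L}+C_Lv^{5/2}$. It changes fourth cumulants by at most $C_Lv^{5/2}$. This proves (R3).

*The operator bound in (R2).* For finitely supported real coefficients $(c_E)$, put $h=\sum_Ec_Ew_E$. By (A.3) and Cauchy–Schwarz, $\|h\|\le\|c\|$. A unit translation changes $h$ by at most $CL^{-1/2}\|c\|$ in $\ell^2$. Since $\gamma$ has range $2$ and entries at most $2v$ in modulus,
$$\sum_{e,e'}\gamma_{ee'}h_eh_{e'}\le\sum_{z,\mu,\nu}h_{(z,\mu)}\Sigma_{\mu\nu}h_{(z,\nu)}+CL^{-1/2}v\|c\|^2\le(1+CL^{-1/2})v\|c\|^2 .$$
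Passing to $X'$ changes each covariance by $O_L(v^{3/2})$ and preserves the finite range. Hence $\gamma'\le(1+L^{-1/4})vI$.

*The bound on $\Sigma'$.* Fix a unit vector $\omega\in\mathbb R^2$. Define
$$F_i(B)=\sum_\mu\omega_\mu\Phi^1_{i,(B,\mu)},\qquad \Gamma_{ii'}=\sum_B\operatorname{Cov}(F_i(0),F_{i'}(B)).$$
These sums have boundedly many nonzero terms, and $\Gamma$ is symmetric. By (A.12),
$$\omega^\top\Sigma'\omega=\Gamma_{11}+2\Gamma_{12}+2\Gamma_{13}+\Gamma_{22}+O_L(v^{5/2}). \tag{A.14}$$
The last identity in (A.3) gives
$$\Gamma_{1i}=\frac1L\sum_{z,\mu}\omega_\mu\operatorname{Cov}\big(X^1_{(z,\mu)},F_i(0)\big).$$

For $i=1$, this equals $\omega^\top\Sigma\omega\le v$. For $i=2$, only triples of links at mutual distance at most $4$ contribute. Lemma A.5(a) and (R3) therefore give $|\Gamma_{12}|\le Cv^2(\log L)^{3/4}$.

For $i=3$, expand the fourth moments into three pairings and a cumulant. With $\sigma_z=(z^\top\Sigma\omega)\,t_1$, this yields
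$$\Gamma_{13}=L^{-1}\,\mathbb E\,DF_3(0)[\nabla\sigma]+O_L(v^{9/4}),$$
where $DF_3(0)$ is the derivative in $X$ of the polynomial $F_3(0)$. By Lemma A.6, $|\Gamma_{13}|\le Cv^2\sqrt{\log L}$.

Finally, $\Gamma_{22}$ is the limiting variance per block of $\sum_BF_2(B)$ over large squares. By the Gaussian comparison preceding (A.13), it is at most $(1+L^{-1/4})^2v^2$ times its standard Gaussian value, plus $O_L(v^{9/4})$.

Up to boundary terms, (A.3) and (A.5) show that this sum is the first coordinate of
$$\sum_BU_B(h)+\sum_{B,\mu}\omega_\mu U^\times_{(B,\mu)},\qquad h_{(z,\mu)}=\omega_\mu .$$
For standard Gaussian noise, the $U_B(h)$ are independent and the $U^\times$ have finite range of dependence. Lemma A.5(b) and the triangle inequality now give
$$\Gamma_{22}\le v^2\big(\kappa\log L+C\sqrt{\log L}\big).$$
Inserting these bounds in (A.14) proves $\Sigma'\le v'I$. ∎

### A.4 Proof of Lemma A.3

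Write $\xi_j=\xi^{(j)}_{x_j}$ and $\Pi_j=\xi_j\cdots\xi_{K-1}$, with $\Pi_K=1$. Their laws are invariant under conjugation. By Schur's lemma, $\mathbb E\rho(\xi_j)=c_jI$ and $\mathbb E\rho(\Pi_j)=m_jI$, with $|c_j|\le1$.

If there is no large link near the block of $x_j$, then $\xi_j=e^{-\phi}$. On this invariant event, $\phi$ has mean zero. Taylor's formula and (A.1) give
$$c_j=1-\tfrac12c_\rho b_j+O_L(\beta^{-3/2}),\qquad\|\rho(\xi_j)-I\|_2\le C\sqrt{\log L/\beta}. \tag{A.15}$$
Here $b_j=\operatorname{Var}\varphi^1_{x_j}$, which satisfies the stated bound by (R2).

Fix $j$ and resample the original noise within distance $2L^{j+1}$ of $x$. We mark the resulting objects by a circle. Then $\Pi^\circ_{j+1}$ has the law of $\Pi_{j+1}$ and is independent of $\xi_j$. At each level $i>j$, only links within distance $6$ of $x_i$ can change. Put
$$\Delta_i=\sum_e|X^{(i)}_e-X^{\circ(i)}_e| .$$
By (R2), $\|\Delta_{j+1}\|_2\le C\beta^{-1/2}$.

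By (A.1), outside an event of probability $O_L(\beta^{-3})$, neither copy has a large link within distance $10L$ of $x_i$ at any level $i\le K$. Then (A.3), the bounded coefficients of $\varphi$ and the mean value theorem give
$$\Delta_{i+1}\le(L^{-1}+C_L\theta)\Delta_i\le\tfrac12\Delta_i,\qquad|\xi_i^{-1}\xi_i^\circ|\le(C+C_L\theta)\Delta_i .$$
The metric is bi-invariant, so we may sum over $i$. This gives
$$\|\rho(\Pi_{j+1})-\rho(\Pi^\circ_{j+1})\|_2\le C\beta^{-1/2}.$$

Since
$$(m_j-c_jm_{j+1})I=\mathbb E\big[(\rho(\xi_j)-I)\big(\rho(\Pi_{j+1})-\rho(\Pi^\circ_{j+1})\big)\big],$$
(A.15) implies $|m_j-c_jm_{j+1}|\le C\sqrt{\log L}/\beta$. There are at most $C_0\beta/\log L$ levels, so
$$\Big|m_0-\prod_jc_j\Big|\le C/\sqrt{\log L}.$$
The expansion of $c_j$ in (A.15) completes the proof. ∎

## B Proof of Theorem 2.3

We measure how well a region can detect a twist of its boundary. Let $H$ be a finite set of links, some of whose vertices are designated as terminals.

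For a $G$-valued field $h$, let $\mathbb P_h$ be the law of $(h_{e^-}^{-1}Z_eh_{e^+})_{e\in H}$. Its density with respect to $\mathbb P_1$ is
$$\prod_e\frac{p(h_{e^-}Y_eh_{e^+}^{-1})}{p(Y_e)}.$$
The gauge transformation $Y_e\mapsto k_{e^-}^{-1}Y_ek_{e^+}$ maps $\mathbb P_h$ to $\mathbb P_{hk}$. Let $\mathcal I_H$ consist of the events invariant under all such transformations with $k=1$ on the terminals.

Let $\mathcal L_H(h)$ be the conditional expectation of the above density given $\mathcal I_H$, under $\mathbb P_1$. It depends only on the terminal values of $h$. By (A-1),
$$\mathcal L_H(ah)=\mathcal L_H(h)\quad\text{for constant }a\in G. \tag{B.1}$$

For a $\mathfrak g$-valued field $f$, define the score $S_H(f)=\frac d{d\tau}\mathcal L_H(e^{\tau f})|_{\tau=0}$. All densities are smooth and positive on compact spaces, so derivatives commute with expectations. The score is centered, linear in $f$ and zero for constant $f$. Conditional expectation contracts $L^2$, so
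$$\mathbb E_1S_H(f)^2\le J_0\sum_{e\in H}|\nabla f_e|^2 . \tag{B.2}$$
Here $J_0=(1+o(1))\beta$ is the Fisher information of one link, see Lemma D.3.

A *cell* of side $\ell$ consists of the links located in a translate of $[0,\ell)^2$. Its terminals are the boundary vertices of the closed square. We use coordinates $r=(r_1,r_2)$ in units of $\ell$ and index cells by their centers $z$. With $S_z^{\mu,a}=S_z(r_\mu t_a)$, we have
$$\mathbb E_1\,S_z^{\mu,a}S_z^{\nu,b}=J(\ell)\,\delta_{\mu\nu}\delta_{ab}$$
for a number $J(\ell)$, and $J(1)=J_0$.

Indeed, the factor $\delta_{ab}$ comes from conjugation invariance. The links on the boundary contribute independently and equally in the two directions. The remaining links have all the symmetries of the square, by (A-1). This gives $\delta_{\mu\nu}$.

Suppose that $J(\ell)\le\bar J$ and $\bar J\ge\beta/C_0$. For a smooth real function $F$, (B.2) gives
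$$\Big\|S_z(Ft_c)-\sum_\mu\partial_\mu F(z)S_z^{\mu,c}\Big\|_2\le C\bar J^{1/2}\sup_{\text{cell}}|\nabla^2F| . \tag{B.3}$$

If $H$ is a union of cells and its terminals lie on cell boundaries, then $\mathcal I_H$ is contained in the $\sigma$-field generated by the independent $\mathcal I_z$. Consequently,
$$S_H(f)=\mathbb E_1\Big[\sum_zS_z(f)\,\Big|\,\mathcal I_H\Big]. \tag{B.4}$$

The following lemma is the counterpart of Lemma A.2.

**Lemma B.1.** Fix $\varepsilon>0$. For large $L$ and $\beta$, uniformly in $\ell$, the conditions $J(\ell)\le\bar J$ and $\bar J\ge\beta/C_0$ imply
$$J(L\ell)\le\bar J-(1-\varepsilon)\kappa\log L .$$

**Lemma B.2.** Let $a$ be Haar distributed. Given $a$, let $Y$ have a smooth positive density on a compact manifold, with Fisher information of trace at most $D\mathcal J$. If $u=c_\rho/\mathcal J\le1$, then
$$\mathbb E\big\|\mathbb E[\rho(a)\mid Y]\big\|^2\le1-u+2u^2 .$$

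*Proof of Theorem 2.3.* Fix $0<s'<\min(s,s_c)$ and $C_0>2/(1-\kappa s')$. In this proof, let $K=\lfloor s'\beta/\log L\rfloor$. By Lemma B.1,
$$J(L^j)\le\bar J_j:=J_0-j(1-\varepsilon)\kappa\log L\qquad(j\le K).$$

Consider the boundaries of the squares $x+[-L^j,L^j]^2$ and $y+[-L^j,L^j]^2$, for $0\le j\le K$. By (A-3), these circuits are disjoint and lie in $\Lambda$. On each circuit, choose a vertex $o$ and reveal all ratios $g_o^{-1}g_z$ along it. This can only increase $q_\rho$.

After the corresponding known gauge transformation, $g$ is constant on each circuit. These constants and the remaining $g_z$ are independent and Haar distributed. Each circuit thus becomes a single vertex, and the graph becomes a chain of pieces from $x$ to $y$. Among them are $2K$ annuli, each a union of cells of side $L^j$ for some $j<K$.

By (B.1), the law of the data in a piece depends only on the unknowns relative to its first terminal. These relative unknowns are independent across pieces. The posterior mean of $\rho(g_x^{-1}g_y)$ is therefore a product of independent matrices $M_i$, one for each piece. By conjugation invariance, $\mathbb EM_iM_i^*=q_iI$ with $q_i\le1$. Hence
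$$q_\rho\le\prod_iq_i. \tag{B.5}$$

Consider an annulus $H$ of level $j$, with its two circuits as terminals. Let $a$ be the ratio of the two constants. Integrating out the interior unknowns gives the likelihood ratio $\mathcal L_H$. The Fisher information at $a=1$ in direction $t_c$ is therefore $\mathbb E_1S_H(Ft_c)^2$, for any $F$ equal to $0$ on the inner circuit and $1$ on the outer. Gauge transformations at the outer circuit show that the trace of the information is the same at every $a$.

In cell units, take $F=\log|r|/\log L$, where $|r|$ is the Euclidean distance to the center. Smoothly modify it to equal $0$ for $|r|\le2$ and $1$ for $|r|\ge L$, keeping $|\nabla^iF|\le C|r|^{-i}/\log L$ for $i=1,2$. By (B.3) and (B.4),
$$\mathbb E_1S_H(Ft_c)^2\le\bar J_j\Big(\frac{2\pi}{\log L}+\frac C{\log^2L}\Big)\le\frac{2\pi(1+\varepsilon)\bar J_j}{\log L}.$$

Lemma B.2 thus applies with $u_j=c_\rho\log L/(2\pi(1+\varepsilon)\bar J_j)=O_L(1/\beta)$. Each level occurs twice in (B.5), so
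$$\limsup_{\beta\to\infty}q_\rho\le\exp\Big(-\frac{c_\rho}{\pi(1+\varepsilon)}\int_0^{s'}\frac{d\tau}{1-(1-\varepsilon)\kappa\tau}\Big).$$
Let $\varepsilon\downarrow0$ and then $s'\uparrow\min(s,s_c)$. Since $c_\rho/(\pi\kappa)=8c_\rho/(3c_G)$, the theorem follows. ∎

### B.1 Proof of Lemma B.1

We subtract from the score a term whose conditional expectation vanishes. The term is built from the fundamental solution of plane elasticity.

*The kernel.* Let $R=L/\log L$. In polar coordinates $(|r|,\vartheta)$, consider the vector field
$$\frac1{\log R}\Big(\log\frac R{|r|}\,(1,0)+\frac16(\cos2\vartheta,\sin2\vartheta)\Big).$$
Its squared gradient is $\frac{10}9(|r|\log R)^{-2}$, and its divergence is $-\frac23\cos\vartheta/(|r|\log R)$.

Use radial cutoffs on $[1,2]$ and $[R/2,R]$ to obtain a smooth even field $\zeta$, equal to $(1,0)$ for $|r|\le1$ and to $0$ for $|r|\ge R$. Then $|\nabla^i\zeta|\le C|r|^{-i}/\log R$ for $i=1,2$. Since $\frac{10}9+\frac29=\frac43$,
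$$\int|\nabla\zeta|^2+(\operatorname{div}\zeta)^2=\frac{8\pi}{3\log R}+O\Big(\frac1{\log^2R}\Big). \tag{B.6}$$

*A term with zero projection.* Let $H$ be a cell of side $L\ell$, divided into $L^2$ cells of side $\ell$. Let $\mathcal Z$ be the set of centers at distance more than $R$ from the boundary of $H$.

Fix $z\in\mathcal Z$ and indices $\nu,b,c$. Generate the data of cell $z$ with the field $h=\exp(\tau r_\nu t_b)$, and those of all other cells with the field $1$. Then apply the gauge transformation
$$k=\exp(\tau'\zeta_\nu(\cdot-z)t_c).$$
It equals $1$ on the terminals of $H$, so it does not change the law on $\mathcal I_H$. Therefore
$$\mathbb E_1\Big[\mathcal L_z(hk)\prod_{z'\ne z}\mathcal L_{z'}(k)\,\Big|\,\mathcal I_H\Big]$$
does not depend on $\tau'$.

On cell $z$, the field $k$ is the constant $\exp(\tau'\delta_{\nu1}t_c)$. By (B.1), $\mathcal L_z(hk)=\mathcal L_z(k^{-1}hk)$. Taking the mixed derivative at $\tau=\tau'=0$, we find that
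$$\delta_{\nu1}\sum_af_{abc}S_z^{1,a}+\sum_{z'\ne z}S_z^{\nu,b}\,S_{z'}\big(\zeta_\nu(\cdot-z)t_c\big)$$
has zero conditional expectation given $\mathcal I_H$. Here $f_{abc}$ are the structure constants from Lemma D.1.

Multiply by $f_{1bc}/c_G$ and sum over $z,\nu,b,c$. Then $\sum_{z\in\mathcal Z}S_z^{1,1}+\mathcal U$ has zero conditional expectation, where
$$\mathcal U=\sum_{z\in\mathcal Z}\sum_{z'\ne z}\mathcal U_{zz'},\qquad \mathcal U_{zz'}=\frac1{c_G}\sum_{\nu,b,c}f_{1bc}\,S_z^{\nu,b}\,S_{z'}\big(\zeta_\nu(\cdot-z)t_c\big).$$

Scores of distinct cells are centered and independent, so $\mathcal U$ is orthogonal to each $S_z^{1,1}$. Subtract $\alpha$ times the above term in (B.4). For $0\le\alpha\le1$, we obtain
$$L^2J(L\ell)\le\bar J\big(L^2-(2\alpha-\alpha^2)|\mathcal Z|\big)+\alpha^2\,\mathbb E_1\mathcal U^2 . \tag{B.7}$$

*The variance of $\mathcal U$.* The term $\mathcal U_{zz'}$ is correlated only with itself and with $\mathcal U_{z'z}$. Put $r=z'-z$. By (B.3) and Lemma D.1, up to errors of at most $C\bar J^2|r|^{-3}/\log^2R$,
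$$\mathbb E_1\mathcal U_{zz'}^2=\frac{J(\ell)^2}{c_G}|\nabla\zeta(r)|^2,\qquad \mathbb E_1\mathcal U_{zz'}\mathcal U_{z'z}=\frac{J(\ell)^2}{c_G}\sum_{\mu,\nu}\partial_\mu\zeta_\nu(r)\,\partial_\nu\zeta_\mu(r).$$
In the second formula, the sign from $f_{1cb}=-f_{1bc}$ cancels the sign from $\nabla\zeta(-r)=-\nabla\zeta(r)$. Both expectations vanish for $|r|>R+1$.

Replacing the sums over $r$ by integrals costs $O(\bar J^2/\log^2R)$ for each $z$. Integration by parts turns the second integrand into $(\operatorname{div}\zeta)^2$. Terms with $z'\notin\mathcal Z$ are absent from the second sum. This affects $O(RL)$ values of $z$, each by $O(\bar J^2/\log R)$.

By (B.6), there is thus a sequence $\varepsilon_L\to0$ with
$$\mathbb E_1\mathcal U^2\le(1+\varepsilon_L)\frac{L^2\bar J^2}{\kappa\log L},\qquad|\mathcal Z|\ge(1-\varepsilon_L)L^2 .$$
Choose $\alpha=\kappa\log L/\bar J$, which tends to $0$ as $\beta\to\infty$. Then (B.7) gives
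$$J(L\ell)\le\bar J-(1-3\varepsilon_L-\alpha)\kappa\log L,$$
and the lemma follows. ∎

### B.2 Proof of Lemma B.2

Let $M=\mathbb E[\rho(a)\mid Y]$ and $q=\mathbb E\|M\|^2$. Let $s_i$ be the score along the curve $ae^{\tau t_i}$, and put $m_i=\langle M,\rho(a)d\rho(t_i)\rangle$. Integration by parts in $a$ gives
$$\sum_i\mathbb E\,m_is_i=c_\rho\,\mathbb E\langle M,\rho(a)\rangle=c_\rho q .$$

The matrices $\rho(a)d\rho(t_i)$ are orthogonal to $\rho(a)$. By Lemma D.1, they are also mutually orthogonal with squared norm $c_\rho/D$. Bessel's inequality gives
$$\sum_i\mathbb Em_i^2\le\frac{c_\rho}D\,\mathbb E\|M-\rho(a)\|^2=\frac{c_\rho}D(1-q).$$
Cauchy–Schwarz now yields $1-q\ge uq^2$. So either $q\le1-u$ or $q\le1-u(1-u)^2$, and both imply the claim. ∎

## C Proofs of Theorem 2.4 and Corollaries 2.5, 2.6

*Proof of Theorem 2.4.* For $s\ge s_c$, Theorem 2.3 gives $M_\rho\to0$ in $L^2$ for every nontrivial $\rho$. The Peter–Weyl theorem gives the convergence to Haar measure.

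Let $s<s_c$ and $m=(1-s/s_c)^{4c_\rho/(3c_G)}$. There are countably many $\rho$, so a diagonal argument lets $L\to\infty$ in Theorem 2.2 for all of them at once. Since
$$\mathbb E\chi_\rho(g_xT_Lg_y^{-1})=\mathbb E\langle M_\rho,\rho(T_L)\rangle,$$
Theorems 2.2 and 2.3 give
$$\mathbb E\|M_\rho-m\rho(T_L)\|^2=q_\rho-2m\,\mathbb E\langle M_\rho,\rho(T_L)\rangle+m^2\le o(1).$$
Hence $q_\rho\to m^2$, and $\rho(T_L)^{-1}M_\rho\to mI=e^{-c_\rho\tau/2}I$ in $L^2$. The Peter–Weyl theorem again gives the convergence of the posterior. ∎

*Proof of Corollary 2.5.* All but a fraction $O(\delta)$ of the pairs are at distance at least $\delta N$ from each other and more than $\delta N$ from the boundary. Every sequence of such pairs satisfies (A-3), so (2.2) holds uniformly over them. Let $\delta\downarrow0$. ∎

*Proof of Corollary 2.6.* Let $h$ be a sample from the posterior. Given $g$ and $Z$, the field $U=hg^{-1}$ has law $\langle\cdot\rangle_Z$. Moreover,
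$$\chi_\rho(U_x^{-1}U_y)=\langle\rho(g_x^{-1}g_y),\rho(h_x^{-1}h_y)\rangle .$$
Given $Y$, the fields $g$ and $h$ are independent and have the same law. The expectation is therefore $q_\rho$.

For $SU(m)$, (A-2) holds with $|X|^2=-\operatorname{tr}X^2$. Then $c_G=2m$, and the defining representation has $c_\rho=(m^2-1)/m$. ∎

## D Background results

**Lemma D.1.** The algebra $\mathfrak g$ has no nonzero invariant vector, and every invariant bilinear form on it is a multiple of the inner product. The constants $f_{abc}=\langle[t_a,t_b],t_c\rangle$ are totally antisymmetric, and
$$\sum_{b,c}f_{abc}f_{a'bc}=c_G\delta_{aa'} .$$

*Proof.* The complexification of a compact simple Lie algebra is simple, so Schur's lemma gives the first sentence. The rest follows from invariance of the inner product and the definition of $c_G$. ∎

We use two forms of the Baker–Campbell–Hausdorff formula. Up to cubic terms,
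$$\log(e^Ue^Xe^{-W})=X+U-W+\tfrac12\big([U,X]-[U,W]-[X,W]\big). \tag{D.1}$$
The derivative $\mathcal D(X;U,W):=\frac d{d\tau}\log(e^{-\tau U}e^Xe^{\tau W})|_{\tau=0}$ is linear in $(U,W)$ and satisfies
$$\mathcal D(X;U,W)=W-U-\tfrac12[U+W,X]+\tfrac1{12}\big[X,[X,W-U]\big]+O(|X|^3). \tag{D.2}$$

Rosenthal's inequality [15] states that independent centered random variables $\zeta_i$ satisfy
$$\Big\|\sum_i\zeta_i\Big\|_{16}\le C\Big(\sum_i\|\zeta_i\|_2^2\Big)^{1/2}+C\Big(\sum_i\|\zeta_i\|_{16}^{16}\Big)^{1/16}. \tag{D.3}$$

**Lemma D.2.** For $X$ near $0$ on the links of a block, there is a unique small mean-zero field $\phi=\phi(X)$ such that $\log(e^{\phi_{e^-}}e^{X_e}e^{-\phi_{e^+}})$ is divergence-free. It is smooth in $X$ and commutes with conjugation. For sufficiently small $r_L$, step 2 of COARSEN has at most one solution.

*Proof.* At $(\phi,X)=0$, the derivative of the divergence in $\phi$ is the block Laplacian, up to sign. This is invertible on mean-zero fields, so the implicit function theorem gives the first two assertions.

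Two solutions of step 2, with fields $A$ and $A'$, differ by a gauge transformation of oscillation $O_L(r_L)$. After left multiplication by a constant, this transformation has the form $e^\phi$ with $\phi$ small and of mean zero, again by the implicit function theorem. The constant only conjugates $A'$, which remains divergence-free. Uniqueness gives $\phi=\phi(A)=0$. The two solutions thus differ by a constant, which is fixed at the corner. ∎

**Lemma D.3.** Under (A-1) and (A-2), the original noise is $v_0$-regular for $v_0=\beta^{-1}+\beta^{-3/2}$, provided $L$ and $\beta$ are large. Moreover, $J_0/\beta\to1$.

*Proof.* By (A-2) and compactness, $V(h)\ge|h|^2/C$. A link is therefore large with probability at most $C\beta^{D/2}e^{-\sqrt\beta/C}$.

On $|X|\le\theta$, we have $\beta|X|^4\le1$. There, the density of $\log Z_e$ is proportional to
$$e^{-\beta|X|^2/2}\big(1+O(|X|^2+\beta|X|^4)\big).$$
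Each fixed moment of $\sqrt\beta X_e$ thus differs from its standard Gaussian value by $O(1/\beta)$. Odd moments vanish by inversion symmetry. With independence, this gives (R1)–(R4).

Finally, integration by parts gives
$$J_0=\beta\,\mathbb E\,\frac{d^2}{d\tau^2}V(e^{\tau t_1}Z_e)\Big|_{\tau=0}.$$
The expectation tends to $1$, because $Z_e\to1$ in probability. ∎
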